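\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Universality of level sets of local times]{Universality of level sets of local times and multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of the set of sites which an asymptotically stable recurrent random walk visits exactly $h$ times. When the index of stability equals the dimension, this set converges, in the whole subcritical range of $h$, to a multiplicative chaos measure of the limiting process. The result covers every centred planar walk with finite variance, and so extends a theorem of Jego on the simple random walk. It also covers walks on $\mathbb Z$ attracted to a Cauchy law, for which the limit is constructed here. For walks on $\mathbb Z$ with index in $(1,2)$ the same argument gives a local form of the Ray--Knight theorem, which holds down to the sites visited only once. We need no symmetry and no moment assumptions beyond those of the invariance principle.
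\end{abstract}

\keywords{Random walk, local time, thick points, multiplicative chaos, Ray--Knight theorem}
\subjclass{Primary 60G50; Secondary 60J55, 60G57, 60F17}
\maketitle

\section{Introduction}
Let $\{S_k\}$ be a random walk on $\mathbb Z^d$, $d\in\{1,2\}$, with $S_0=0$ and with a step $X$ whose support generates the group $\mathbb Z^d$. Suppose that, for an increasing sequence $c_n$, the law of $S_n/c_n$ converges to a genuinely $d$-dimensional stable law of index $\alpha$. The processes $Y^n_t:=S_{\lfloor nt\rfloor}/c_n$ then converge in the Skorokhod space to a strictly stable process $Y$. We consider two cases, in both of which the walk is recurrent:
\begin{itemize}
\item[(C)] $\alpha=d$ and $c_n=n^{1/d}$;
\item[(S)] $d=1$ and $1<\alpha\le2$.
\end{itemize}
The critical case (C) consists of the centred planar walks with finite variance and of the walks on $\mathbb Z$ for which $S_n/n$ has a (possibly shifted) Cauchy limit.

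Let $p_t$ be the density of $Y_t$ and put
$$
\kappa:=p_1(0),\qquad g_\lambda(x):=\int_0^\infty e^{-\lambda t}p_t(x)\,dt,\qquad g:=g_1.
$$
For the walk we set
$$
G_\nu(x):=\sum_{k=0}^\infty\Big(\frac{\nu}{\nu+1}\Big)^k\pr(S_k=x),\qquad
\gamma_\nu:=G_\nu(0),\qquad b_n:=\frac n{c_n^d}.
$$
Write $L(k,x):=\sum_{j\le k}I(S_j=x)$ for the local time. Given integers $h_n\ge1$, we describe the level sets by the measures
$$
\Xi_{n,k}:=\sum_xI(L(k,x)=h_n)\,\delta_{x/c_n},\qquad
\Xi^+_{n,k}:=\sum_xI(L(k,x)\ge h_n)\,\delta_{x/c_n}.
$$
They will be normalised by
$$
m_n:=\frac{n+1}{\gamma_n^2}\Big(1-\frac1{\gamma_n}\Big)^{h_n-1}.
$$
Finite measures carry the weak topology, and $|M|$ is the total mass of $M$.

\begin{theorem}\label{T1}
Assume \textup{(C)}, and let $h_n/(\kappa\log^2n)\to a\in[0,1)$. There are finite non-atomic random measures $M^a_t$, $t>0$, such that, for every $t>0$,
\begin{equation}\label{T1.1}
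\Big(Y^n,\ \frac{\Xi_{n,nt}}{m_n},\ \frac{\Xi^+_{n,nt}}{\gamma_nm_n}\Big)
\Rightarrow\big(Y,\ M^a_t,\ M^a_t\big).
\end{equation}
The measure $M^a_t$ is a function of the path of $Y$, and this function is the same for all walks attracted to $Y$. Moreover, $|M^a_t|>0$ almost surely and $\e|M^a_t|=t^{1+a}/\Gamma(2+a)$.
\end{theorem}

Here $m_n=n^{1-a+o(1)}$. For $a>1$ the probability that any site is visited $h_n$ times by time $n$ tends to zero, so the theorem covers the whole subcritical range. Apart from $Y$, the step distribution enters only through the number $\gamma_n$. The limit is obtained from the explicit densities \eqref{rhoC} below, and we call it the multiplicative chaos of $Y$; see Remark \ref{R.palm}.

In case (S) the process $Y$ has local times $\ell_t(x)$. The limit is then the occupation density of the field $x\mapsto\ell_t(x)$. Put $\chi(u):=g(0)^{-2}e^{-u/g(0)}$.

\begin{theorem}\label{T2}
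Assume \textup{(S)}, and let $h_n/b_n\to u\in[0,\infty)$. If $\alpha=2$, assume also that $u>0$ and $\e X^2=\infty$. There are finite non-atomic random measures $\Lambda^u_t$, $t>0$, such that, for every $t>0$,
\begin{equation}\label{T2.1}
\Big(Y^n,\ \frac n{c_n^2}\,\Xi_{n,nt}\Big)\Rightarrow\big(Y,\ \Lambda^u_t\big).
\end{equation}
They are functions of the path of $Y$, the same for all walks attracted to $Y$, and
\begin{equation}\label{T2.2}
\int_0^\infty e^{-t}\,\e\Lambda_t^u(dx)\,dt=\chi(u)g(x)\,dx.
\end{equation}
For $f\in C_c(\mathbb R)$, $\varphi\in C_c(0,\infty)$ and almost every $t$, almost surely
\begin{equation}\label{T2.3}
\int_0^\infty\varphi(u)\Lambda^u_t(f)\,du=\int f(x)\varphi(\ell_t(x))\,dx.
\end{equation}
\end{theorem}

Both theorems hold jointly for finitely many times and levels. They also hold for killed walks.

\begin{corollary}\label{C.killed}
Let $D$ be an open interval, half-line or disc containing the origin, and let $T_n:=\min\{k:S_k/c_n\notin D\}$. Under the assumptions of either theorem, $\Xi_{n,T_n}/m_n$ converges in law, jointly with $Y^n$, in the vague topology on $D$. For given $a$ or $u$, the limit is a function of $Y$ which does not depend on the walk.
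\end{corollary}

Constant levels are allowed in Theorem \ref{T2}. This gives a limit law for the rarely visited sites.

\begin{corollary}\label{C.rare}
Assume \textup{(S)} with $\alpha<2$, and let $N_k(n)$ be the number of sites visited exactly $k$ times by time $n$. Then, for every $k$,
$$
\frac n{c_n^2}\big(N_1(n),\ldots,N_k(n)\big)\Rightarrow(Z,\ldots,Z),
$$
where $Z=|\Lambda^0_1|$ and $\e Z=1/(g(0)^2\Gamma(2/\alpha))$.
\end{corollary}

\begin{remark}
Infinite variance is necessary in Theorem \ref{T2}. Otherwise $n/c_n^2$ has a positive limit, and integer-valued measures cannot converge to a non-zero measure without atoms. We do not treat the value $a=1$, nor walks with $\alpha=d$ outside the normal domain of attraction.\hfill$\diamond$
\end{remark}

Knight \cite{Knight} obtained the scaling limit of the local time field of the simple random walk on $\mathbb Z$ from a Markov property in the space variable. Denisov and Wachtel \cite{DW} replaced this property by Green function asymptotics and the moment formula of Darling and Kac \cite{DK}. In this way they obtained limits for the local times of killed and reflected walks in case (S). Limit theorems for the rescaled field, even functional ones, do not see the set where the local time equals a prescribed integer. Theorem \ref{T2} is their local counterpart. For rarely visited sites, the closest work that we know is that of Deligiannidis, Gou\"ezel and Kosloff \cite{DGK} on the growth rate of the boundary of the range.

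In case (C) the process $Y$ has no local times, and the natural question concerns the exceptionally often visited sites, or thick points. It goes back to Erd\H os and Taylor \cite{ET}. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} showed that the planar simple random walk has $n^{1-a+o(1)}$ thick points. This exponent was obtained for wider classes of symmetric walks by Bass and Rosen \cite{BR} and by Jego \cite{J2}, and its analogue for the Cauchy process by Daviaud \cite{Dav}. The chaos of planar Brownian motion was constructed by Bass, Burdzy and Khoshnevisan \cite{BBK} for part of the subcritical range, and for all of it by A\"\i d\'ekon, Hu and Shi \cite{AHS} and by Jego \cite{J1}.

The closest predecessor of Theorem \ref{T1} is the theorem of Jego \cite{J3}. It states that the thick points of the continuous-time planar simple random walk, stopped on leaving a domain, converge to Brownian chaos. Abe and Biskup \cite{AB} treated the simple random walk at multiples of the cover time, where the limit is Gaussian chaos. A recent account of the planar results is given in the introduction of \cite{HLOZ}. As far as we know, no scaling limit of thick points was available for general steps, and the Cauchy chaos had not been constructed.

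As in \cite{DW}, all our computations are made with Green functions. However, we do not identify the limit through its moments. We sample the path at Poisson times and compute exactly the conditional mean of the level set given the sample. We then show that the level set is close to this conditional mean, provided that it does not concentrate in small balls. This is an analogue of Kahane's martingale construction of Gaussian chaos \cite{Kahane}, whose independence of the approximation was proved by Shamov \cite{Shamov}. Cutting the path into conditionally independent pieces is also central in \cite{J3}. Concentration in small balls is excluded by a second moment bound. In case (C) we truncate it in the manner of Berestycki \cite{Ber}, and we evaluate the truncated moment by killing the walk at a small rate inside a ball. No strong approximation or isomorphism theorem is used.

\section{Asymptotic behaviour of level sets at a geometric time}
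In this section we assume either (C) with $h_n/(\kappa\log^2n)\to a\ge0$, or (S) with $h_n/b_n\to u\ge0$. We write $h$ for $h_n$, and $B(x,r)$ for a closed ball. The constants $c,C$ may change from line to line.

\begin{proposition}\label{P.green}
Let $\lambda>0$ and $x_n/c_n\to x$, with $x\neq0$ in case \textup{(C)}. Then
\begin{equation}\label{green1}
G_{n/\lambda}(x_n)/b_n\to g_\lambda(x).
\end{equation}
In case \textup{(C)}, $\gamma_{nt}-\gamma_n\to\kappa\log t$ for $t>0$. Furthermore, for every $\eps>0$ there is $C_\eps$ such that, for $n\ge2$ and $|v|\le c_n/2$,
\begin{equation}\label{green2}
\Big|G_n(v)-\kappa\log\frac n{1+|v|^d}\Big|\le\eps\log\frac n{1+|v|^d}+C_\eps.
\end{equation}
\end{proposition}

\begin{proof}
Let $k_0$ be the period of the walk. The local limit theorem of Gnedenko and Rva\v ceva \cite{GK,Rva} gives, uniformly in $x$,
\begin{equation}\label{llt}
\frac1{k_0}\sum_{i=0}^{k_0-1}\pr(S_{k+i}=x)=c_k^{-d}\big(p_1(x/c_k)+o(1)\big).
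\end{equation}
In particular $\pr(S_k=x)\le Cc_k^{-d}$. The terms of $G_{n/\lambda}(x_n)/b_n$ with $k\ge\eps n$ form a Riemann sum, which tends to $\int_\eps^\infty e^{-\lambda t}p_t(x)\,dt$. In case (S), Karamata's theorem bounds the sum of the other terms by $C\eps^{1-1/\alpha}$ for large $n$.

In case (C) we have $|1-\e e^{i\theta\cdot X}|\le C|\theta|^d$, and the truncation inequality gives $\pr(|S_k|\ge y)\le Cky^{-d}$. On the event $\{S_k=v\}$, one of the two halves of the path has displacement at least $|v|/2$. Applying the local bound to the other half, we get
\begin{equation}\label{lld}
\pr(S_k=v)\le C|v|^{-d},\qquad v\neq0.
\end{equation}
So the terms with $k<\eps n$ contribute at most $C\eps|x|^{-d}$. This proves \eqref{green1}.

The terms of $\gamma_{nt}-\gamma_n$ with $k<\eps n$ contribute $O(\eps)$. Hence this difference tends to $\kappa\int_0^\infty(e^{-s/t}-e^{-s})s^{-1}ds=\kappa\log t$.

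Finally, choose $A$ so large that the left side of \eqref{llt} at $x=v$ is within $\eps/k$ of $\kappa/k$ for all $k\ge J:=A(1+|v|^d)$. By \eqref{lld}, the terms of $G_n(v)$ with $k<J$ have a bounded sum. Since $\sum_{k\ge J}k^{-1}(n/(n+1))^k=\log^+(n/J)+O(1)$, we obtain \eqref{green2}.
\end{proof}

From now on we take a copy of the walk for each $n$, coupled in any way for which $Y^n\to Y$ almost surely. We still denote it by $\{S_k\}$. Let $\zeta$ be a standard exponential variable and let $\mathcal N$ be a Poisson process of rate one, independent of each other and of the paths. Put
$$
\tau:=\mathcal N(n\zeta),\qquad L(x):=L(\tau,x),\qquad\mu_n:=\Xi_{n,\tau}/m_n.
$$
Then $\pr(\tau\ge k)=(n/(n+1))^k$, so $G_n$ is the Green function of the walk killed after time $\tau$. By the strong Markov property,
\begin{equation}\label{one}
\pr(L(x)=h)=\frac{G_n(x)}{\gamma_n^2}\Big(1-\frac1{\gamma_n}\Big)^{h-1}=m_n\pr(S_\tau=x).
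\end{equation}
Thus $\e\mu_n$ is a probability measure, and it converges weakly to $g(x)\,dx$.

For each integer $\lambda\ge2$ take a further independent Poisson process, of rate $\lambda-1$. Let $t_1<\dots<t_{K-1}$ be its points in $(0,\zeta)$, and put $t_0=0$, $t_K=\zeta$. Then $K$ is geometric with mean $\lambda$. Given $K$, the spacings $t_i-t_{i-1}$ are independent and exponential with rate $\lambda$. Set
$$
x_i:=S_{\mathcal N(nt_i)},\qquad z_i:=Y_{t_i},\qquad
\mathcal G=\mathcal G_n^\lambda:=\sigma(K,x_0,\ldots,x_K).
$$
Then $x_i/c_n\to z_i$ almost surely. The times $\mathcal N(nt_i)$ cut the path into $K$ \emph{pieces}, which are conditionally independent given $\mathcal G$. Define
$$
w_i(x):=\frac{g_\lambda(x-z_{i-1})\,g_\lambda(z_i-x)}{g_\lambda(z_i-z_{i-1})}.
$$
In the next formulas $J$ runs over the non-empty subsets of $\{1,\ldots,K\}$, and $0^0=1$. In case (C) put
\begin{equation}\label{rhoC}
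\rho_\lambda(x):=\lambda^{-a}\sum_J\frac{(a/\kappa)^{|J|-1}}{(|J|-1)!}\prod_{i\in J}w_i(x).
\end{equation}
In case (S) put
\begin{equation}\label{rhoS}
\rho_\lambda(x):=\frac1{\chi(u)}\sum_J\frac{u^{|J|-1}e^{-u/g_\lambda(0)}}{(|J|-1)!\,g_\lambda(0)^{|J|}}
\prod_{i\in J}\frac{w_i(x)}{g_\lambda(0)}\prod_{i\notin J}\Big(1-\frac{w_i(x)}{g_\lambda(0)}\Big).
\end{equation}
Let $M^{(\lambda)}(dx):=\rho_\lambda(x)\,dx$.

\begin{proposition}\label{P.cond}
We have $\e\rho_\lambda(x)=g(x)$ for $x\ne0$. For every cube $A$,
$$
\e[\mu_n(A)\mid\mathcal G_n^\lambda]\to M^{(\lambda)}(A)\quad\text{in }L^1\text{ as }n\to\infty.
$$
\end{proposition}

\begin{proof}
Write $\tilde\gamma:=\gamma_{n/\lambda}$, and let $y$ be a site different from all the $x_i$. Decompose the $i$th piece at its visits to $y$. Given $\mathcal G$, this piece visits $y$ with probability
$$
\pi_i(y)=\frac{G_{n/\lambda}(y-x_{i-1})\,G_{n/\lambda}(x_i-y)}{\tilde\gamma\,G_{n/\lambda}(x_i-x_{i-1})},
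$$
and in that case the number of visits is geometric with mean $\tilde\gamma$. Therefore
\begin{equation}\label{cond}
\pr(L(y)=h\mid\mathcal G)=\sum_J\binom{h-1}{|J|-1}\frac{(1-1/\tilde\gamma)^{h-|J|}}{\tilde\gamma^{|J|}}
\prod_{i\in J}\pi_i(y)\prod_{i\notin J}(1-\pi_i(y)).
\end{equation}
Take $y=\lfloor c_nx\rfloor$ with $x\notin\{z_0,\ldots,z_K\}$. By \eqref{green1}, $\pi_i(y)\sim w_i(x)b_n/\tilde\gamma$.

In case (S), $\tilde\gamma\sim g_\lambda(0)b_n$ and $m_n\sim\chi(u)c_n/b_n$. In case (C), $\tilde\gamma\sim\gamma_n\sim\kappa\log n$ and $\gamma_n-\tilde\gamma\to\kappa\log\lambda$. Hence, in case (C),
$$
\frac h{\gamma_n^2}\to\frac a\kappa,\qquad\Big(\frac{1-1/\tilde\gamma}{1-1/\gamma_n}\Big)^h\to\lambda^{-a}.
$$
In both cases \eqref{cond} gives, almost surely,
\begin{equation}\label{dens}
\frac{c_n^d}{m_n}\,\pr\big(L(\lfloor c_nx\rfloor)=h\mid\mathcal G\big)\to\rho_\lambda(x).
\end{equation}

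We next compute $\e\rho_\lambda(x)$, first in case (C). On $\{K=k\}$ the vector $(z_1,\ldots,z_k)$ has density $(\lambda-1)^{k-1}\prod_ig_\lambda(z_i-z_{i-1})$. Multiplication by $w_i(x)$ inserts the point $x$ between $z_{i-1}$ and $z_i$. Integrate over the $z_i$, and sum over $k$ and over all $J$ with $|J|=r$. The result factorises at the inserted points. Note that
$$
(\lambda-1)^lg_\lambda^{*(l+1)}(x)=\int_0^\infty e^{-\lambda t}\frac{((\lambda-1)t)^l}{l!}\,p_t(x)\,dt.
$$
The part before the first insertion is the sum of these expressions over $l\ge0$, which is $g(x)$. The part after the last insertion is $\int g=1$. Each of the $r-1$ parts in between contains at least one $z_i$, and so equals
$$
\sum_{l\ge1}(\lambda-1)^lg_\lambda^{*(l+1)}(0)=\int_0^\infty(e^{-t}-e^{-\lambda t})\frac\kappa t\,dt=\kappa\log\lambda.
$$
Hence $\e\rho_\lambda(x)=g(x)\lambda^{-a}\sum_{r\ge1}(a\log\lambda)^{r-1}/(r-1)!=g(x)$.

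In case (S), condition on $(K,z_1,\ldots,z_K)$. The local time at $x$ of the $i$th piece of $Y$ is positive with probability $w_i(x)/g_\lambda(0)$, and is then exponential with mean $g_\lambda(0)$. So $\chi(u)\rho_\lambda(x)$ is the conditional density of $\ell_\zeta(x)$ at $u$. It is continuous in $u\ge0$ and bounded by $1/g_\lambda(0)$. The unconditional density is $\chi(u)g(x)$. Therefore $\e\rho_\lambda(x)=g(x)$ for every $u\ge0$.

By \eqref{one} and the above, both sides of \eqref{dens} are probability densities with respect to $dx\otimes\pr$. Scheff\'e's lemma shows that \eqref{dens} holds in $L^1(dx\otimes\pr)$. The lattice cells meeting $\partial A$ have vanishing expected mass, and the result follows.
\end{proof}

To measure concentration in small balls we use
$$
D_n(\eta):=\e\int\min\{1,\mu_n(B(x,\eta))\}\,\mu_n(dx).
$$
Let $\|\cdot\|$ be the bounded Lipschitz norm. It gives a complete metric for the weak topology on finite measures.

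\begin{proposition}\label{P.main}
Assume that
\begin{equation}\label{D}
\lim_{\eta\to0}\limsup_{n\to\infty}D_n(\eta)=0.
\end{equation}
Then there is a non-atomic random measure $M=M(Y,\zeta)$, a function of $(Y,\zeta)$ with $\e M(dx)=g(x)\,dx$, such that
$$
\lim_{\lambda\to\infty}\e\|M^{(\lambda)}-M\|=0\quad\text{and}\quad\lim_{n\to\infty}\e\|\mu_n-M\|=0.
$$
In particular, $M$ depends on the walk and on $(h_n)$ only through $Y$ and $a$ or $u$.
\end{proposition}

\begin{proof}
If a ball of radius $\delta$ has mass at least $\beta\le1$, then the integral in $D_n(2\delta)$ is at least $\beta^2$. Therefore
\begin{equation}\label{balls}
\pr\Big(\sup_x\mu_n(B(x,\delta))\ge\beta\Big)\le\beta^{-2}D_n(2\delta).
\end{equation}
The main step is to prove that, for every cube $A$,
\begin{equation}\label{conc}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\e\big|\mu_n(A)-\e[\mu_n(A)\mid\mathcal G_n^\lambda]\big|=0.
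\end{equation}

Fix $\eta>0$. Choose finitely many disjoint closed cubes $Q_j\subset A$ of diameter at most $\eta$, such that the integral of $g$ over the rest of $A$ is at most $\eta$. Choose $\varrho>0$ so that their $\varrho$-neighbourhoods $U_j$ are disjoint. We regard the pieces as rescaled by $c_n$. Put
$$
W_j:=\min\{1,\mu_n(Q_j)\},\qquad
W_j':=\e[W_j\mid\mathcal G,\ \text{the pieces starting in }U_j].
$$
By the definition of $D_n$,
$$
\sum_j\e[\mu_n(Q_j)-W_j]\le D_n(\eta),\qquad\sum_j\e W_j^2\le D_n(\eta).
$$
Given $\mathcal G$, the $W_j'$ depend on disjoint sets of pieces, so they are conditionally independent. Consequently,
$$
\e\Big(\sum_j\big(W'_j-\e[W_j\mid\mathcal G]\big)\Big)^2\le\sum_j\e W_j^2\le D_n(\eta).
$$
The expectation in \eqref{conc} is thus at most
\begin{equation}\label{conc2}
2\eta+o(1)+2D_n(\eta)+D_n(\eta)^{1/2}+\sum_j\e|W_j-W_j'|.
\end{equation}

To estimate the last sum, fix $j$ and resample, conditionally on $\mathcal G$, all pieces starting outside $U_j$. This gives a second copy of the killed walk, with corresponding objects $\tilde\mu_n$ and $\tilde W_j$. By Jensen's inequality, $\e|W_j-W_j'|\le\e|W_j-\tilde W_j|$. Call a piece \emph{large} if its diameter is at least $\varrho$. A piece which starts outside $U_j$ and meets $Q_j$ is large. So on $Q_j$ the measures $\mu_n$ and $\tilde\mu_n$ differ only at sites visited by a large piece of one of the two copies.

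Let $\eps>0$. Since $Y^n\to Y$, there is $R=R(\varrho,\eps)$ such that, for large $n$ and with probability at least $1-\eps$, $Y^n$ has at most $R$ jumps of size at least $\varrho/2$ up to time $\tau/n$. Let $\delta<\varrho/4$. By tightness in the Skorokhod space, there is $\delta'>0$ with the following property. With probability at least $1-\eps$, the interval $[0,\tau/n]$ is covered by consecutive half-open intervals of length at least $\delta'$, on each of which $Y^n$ oscillates by less than $\delta$. If $\lambda$ and then $n$ are large, all pieces last less than $\delta'n$, again with probability at least $1-\eps$.

On these three events each piece meets at most two of the intervals, so it is covered by two balls of radius $\delta$. A large piece must then contain a jump of size at least $\varrho/2$, so there are at most $R$ large pieces. The same applies to the second copy. Hence, with probability at least $1-6\eps$,
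$$
|W_j-\tilde W_j|\le4R\Big(\sup_x\mu_n(B(x,\delta))+\sup_x\tilde\mu_n(B(x,\delta))\Big).
$$
Here $R$ does not depend on $\delta$, and $|W_j-\tilde W_j|\le1$. By \eqref{balls} and \eqref{D},
$$
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\e|W_j-\tilde W_j|=0.
$$
Letting $n\to\infty$, $\lambda\to\infty$ and $\eta\to0$ in \eqref{conc2}, in this order, we obtain \eqref{conc}.

Now cover all but $\eps$ of the mass of $g$ by finitely many disjoint cubes $A_l$ of diameter at most $\eps$. Then
$$
\e\|\mu_n-M^{(\lambda)}\|\le\sum_l\e|\mu_n(A_l)-M^{(\lambda)}(A_l)|+4\eps+o(1).
$$
By \eqref{conc} and Proposition \ref{P.cond}, $\lim_\lambda\limsup_n\e\|\mu_n-M^{(\lambda)}\|=0$. So $(M^{(\lambda)})$ is a Cauchy sequence for $\e\|\cdot\|$, and $\mu_n$ converges to its limit $M$. This limit has mean $g(x)\,dx$, and it has no atoms by \eqref{balls}.

Finally, $M$ is the limit both along even and along odd $\lambda$. These two sequences are conditionally independent given $(Y,\zeta)$. Thus $M$ is conditionally independent of itself, which means that it is a function of $(Y,\zeta)$.
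\end{proof}

\begin{remark}\label{R.palm}
Propositions \ref{P.cond} and \ref{P.main} give $\e[M\mid K,z_1,\ldots,z_K]=M^{(\lambda)}$. In case (C), the factorisation in the proof of Proposition \ref{P.cond} therefore describes the path under the measure $M(dx)\,d\pr$. It first runs from $0$ to $x$. It then makes a Poisson collection of loops at $x$, which are bridges of $Y$ whose durations have intensity $at^{-1}e^{-t}dt$. After that it runs freely for an exponential time. For Brownian motion, with an exit time in place of $\zeta$, this is the property that characterises the measures of \cite{BBK,AHS}. We shall not use it.\hfill$\diamond$
\end{remark}

We now pass from $\tau$ to other times.

\begin{proposition}\label{P.times}
Assume \eqref{D}. Let $T_n$ be random integers which, together with the paths, are independent of $(\zeta,\mathcal N)$. Suppose that $T_n/n\to T<\infty$ and $S_{T_n}/c_n\to Y_T$ almost surely. Then $\Xi_{n,T_n}/m_n$ converges in probability, vaguely on $\mathbb R^d\setminus\{Y_T\}$, to the non-atomic measure $M_T$ given by
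\begin{equation}\label{MT}
M_T(f):=\lim_{\delta\to0}\frac1\delta\int_T^{T+\delta}M(Y,s)(f)\,ds,\qquad f\in C_c(\mathbb R^d\setminus\{Y_T\}).
\end{equation}
If $T_n=\lfloor nt\rfloor$ with $t>0$, then $M_t$ is finite and the convergence is weak on $\mathbb R^d$. Moreover, $M_t=M(Y,t)$ for almost every $t$.
\end{proposition}

\begin{proof}
It is enough to argue along a subsequence on which the conditional expectation of $\|\mu_n-M\|$, given the paths and the $T_n$, tends to zero almost surely. Fix the paths and the $T_n$, and let $F$ be a compact set not containing $Y_T$. By right continuity of $Y$ and the assumed convergence, there is $\delta>0$ such that $Y^n$ avoids $F$ during $[T_n/n,T+2\delta]$ for all large $n$.

On the event $\{T<\zeta<T+\delta\}$ we have $T_n\le\tau\le n(T+2\delta)$ for large $n$. On this event, therefore, $\Xi_{n,T_n}/m_n$ eventually coincides with $\mu_n$ on $F$. The event has positive conditional probability, and $\Xi_{n,T_n}$ does not depend on $(\zeta,\mathcal N)$. Hence $\Xi_{n,T_n}(f)/m_n$ converges for every continuous $f$ supported by $F$, and its limit equals $M(Y,s)(f)$ for almost every $s\in(T,T+\delta)$. This proves the first claim. The last claim follows from Lebesgue's differentiation theorem, because $M(Y,t)$ has no atom at $Y_t$.

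Let $T_n=\lfloor nt\rfloor$. The reversed path $(S_{T_n}-S_{T_n-k})_{k\le T_n}$ has the same law as $(S_k)_{k\le T_n}$. Consequently,
$$
\Xi_{n,nt}\big(B(Y^n_t,\delta)\big)\overset{d}{=}\Xi_{n,nt}\big(B(0,\delta)\big).
$$
Almost surely $Y_t\ne0$ and $M_t$ has no atom at the origin. By the first claim, the right side divided by $m_n$ tends to zero in probability as $n\to\infty$ and then $\delta\to0$. So no mass accumulates at $Y_t$. The supports are almost surely bounded uniformly in $n$, and weak convergence follows.
\end{proof}

To verify \eqref{D} we need a two-point estimate. Recall that a transient Markov chain, observed only at its visits to $\{x,y\}$, has transition matrix $\mathrm{Id}-\mathsf G^{-1}$. Here $\mathsf G$ is the restriction of its Green function to $\{x,y\}$.

\begin{proposition}\label{P.two}
Suppose that this matrix has diagonal entries at most $p$, off-diagonal entries at most $q$, and row sums at least $1-\omega$. Given that the chain hits $\{x,y\}$, the probability that it visits both $x$ and $y$ exactly $h$ times is at most
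$$
\omega q\sum_{r\ge0}\beta_r(\beta_r+\beta_{r+1}),\qquad\text{where }\beta_r:=\binom{h-1}rq^rp^{h-1-r}.
$$
\end{proposition}

\begin{proof}
Suppose that $x$ is hit first; the other case is the same. There are $\binom{h-1}r^2$ sequences of visits with $r+1$ runs of each state. Each has probability at most $q^{2r+1}p^{2h-2-2r}\omega$. There are $\binom{h-1}{r+1}\binom{h-1}r$ sequences with $r+2$ runs of $x$ and $r+1$ runs of $y$. Each has probability at most $q^{2r+2}p^{2h-3-2r}\omega$. Summing over $r$ gives the bound.
\end{proof}

\section{Proof of Theorem \ref{T1}}
We first verify \eqref{D}. Write $\gamma:=\gamma_n$ and $G(x,y):=G_n(y-x)$. By Proposition \ref{P.green},
$$
\gamma\sim\kappa\log n,\qquad h/\gamma^2\to a/\kappa,\qquad m_n=n^{1-a+o(1)}.
$$
Fix $a'\in(a,1)$, then $\vartheta\in(0,1/4)$ with $a<(1-\vartheta)a'$, and $\delta\in(0,1-a)$. Let $\eps>0$ be small. Below, all constants, including those in $O(\cdot)$, are independent of $\eps$, $j$ and $n$.

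We use the radii $r=2^{-j}c_n$ for those $j\ge j_0$ which satisfy $r^d\ge n^\delta$. For such a radius put
$$
l:=\log(n/r^d)=jd\log2,\qquad s:=\kappa l.
$$
Let $B$ be the set of sites within distance $r$ of a site $x$. Let $B'$ be $B$ with $x$, and possibly one more site, removed. Put
$$
\langle\phi\rangle:=\frac1{|B|}\sum_{z\in B'}\phi(z),\qquad\|\phi\|_2:=\langle\phi^2\rangle^{1/2}.
$$
The average of $\log^2(r^d/(1+|v|^d))$ over $|v|\le2r$ is bounded. So if $j_0=j_0(\eps)$ is large, \eqref{green2} gives
\begin{equation}\label{flat}
\|G(y,\cdot)-s\|_2+\|G(\cdot,y)-s\|_2\le\eps s,\qquad y\in B,
\end{equation}
and also $|G_n(v)-s|\le\eps s$ for $r/2<|v|\le r$. All the estimates that follow hold for $n\ge n_0(\eps)$, uniformly in $j$.

For $\theta\in\{1,-\vartheta\}$ define
$$
V:=\frac\theta{s|B|}\,I_{B'},\qquad
Z^V:=\prod_z(1+V(z))^{-L(z)}\ge e^{-\theta\langle L\rangle/s},
$$
and
$$
G^V(y,z):=\sum_{k\ge0}\Big(\frac n{n+1}\Big)^k\e_y\Big[\prod_{i=0}^k(1+V(S_i))^{-1};\ S_k=z\Big].
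$$
For $\theta=1$ we have $0\le G^V\le G$. For $\theta=-\vartheta$ we have $G^V=\sum_{k\ge0}(G|V|)^kG$. In the latter case, \eqref{flat} shows that $G|V|$ has Hilbert--Schmidt norm at most $1/2$ on $B'$. It also shows that $\sum_zG(y,z)|V(z)|$ and $\sum_z|V(z)|G(z,y)$ are at most $1/2$ for $y\in B$. Since $\sum_zG_n(z)=n+1$, for $\theta=-\vartheta$ we get
\begin{equation}\label{legs}
\sum_zG^V(x,z)\le2(n+1),\qquad\sum_zG^V(z,x)\le2(n+1).
\end{equation}

Fix $z\in B$ and put $\phi:=G^V(\cdot,z)$. For both values of $\theta$, the above bounds give $\|\phi\|_2\le4s$. The resolvent identity $G^V=G-GVG^V$, together with \eqref{flat} and the Cauchy--Schwarz inequality, yields
$$
\phi(y)=G(y,z)-\frac\theta s\langle G(y,\cdot)\phi\rangle=G(y,z)-\theta\langle\phi\rangle+O(\eps s),\qquad y\in B.
$$
Averaging over $y\in B'$, we find $\langle\phi\rangle=s/(1+\theta)+O(\eps s)$. Therefore
\begin{equation}\label{GV}
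G^V(y,z)=G(y,z)-\frac{\theta s}{1+\theta}+O(\eps s),\qquad y,z\in B.
\end{equation}

Call the site $x$ \emph{$j$-good} if $\langle L\rangle\le a'sl$ with $B'=B\setminus\{x\}$, and \emph{$j$-bad} otherwise. We first show that few sites of the level set are bad. Take $\theta=-\vartheta$. Since $V(x)=0$, decomposing the path at its visits to $x$ gives
$$
\e[Z^V;\ L(x)=h]=\frac{G^V(0,x)\,\e_xZ^V}{G^V(x,x)^2}\Big(1-\frac1{G^V(x,x)}\Big)^{h-1}.
$$
By \eqref{legs}, $\e_xZ^V=(n+1)^{-1}\sum_zG^V(x,z)\le2$. The potential $V$ moves with $x$. So, by translation invariance and \eqref{legs}, the sum of $G^V(0,x)$ over $x$ is at most $2(n+1)$. Furthermore $G^V(x,x)\ge\gamma$, and by \eqref{GV},
$$
\Big(\frac{1-1/G^V(x,x)}{1-1/\gamma}\Big)^{h-1}
\le\exp\Big\{\frac{h(G^V(x,x)-\gamma)}{\gamma(\gamma-1)}\Big\}
\le\exp\Big\{\frac{a\vartheta l}{1-\vartheta}+C\eps l\Big\}.
$$
If $x$ is $j$-bad, then $Z^V\ge e^{\vartheta a'l}$. By the choice of $\vartheta$, for small $\eps$ we obtain
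\begin{equation}\label{bad}
\sum_x\pr(L(x)=h,\ x\text{ is $j$-bad})\le4m_ne^{-cl}.
\end{equation}

Next we bound the number of pairs. Let $y=x+v$ with $r/2<|v|\le r$. Take $\theta=1$ and $B'=B\setminus\{x,y\}$. If $x$ is $j$-good, then $Z^V\ge e^{-a'l}$. Hence
\begin{equation}\label{kill}
\pr(L(x)=L(y)=h,\ x\text{ is $j$-good})\le e^{a'l}\,\pr^V(L(x)=L(y)=h).
\end{equation}
Under $\pr^V$ the walk is, in addition, killed with probability $V(z)/(1+V(z))$ at each visit to $z$. Its Green function on $\{x,y\}$ is $G^V$. By \eqref{GV}, this matrix equals
$$
\begin{pmatrix}\gamma-s/2&s/2\\ s/2&\gamma-s/2\end{pmatrix}+O(\eps s).
$$
The displayed matrix has eigenvalues $\gamma$ and $\gamma-s$. Since $r^d\ge n^\delta$, we have $\gamma-s\ge\delta\gamma/2$. Its inverse has row sums $1/\gamma$ and off-diagonal entries $-s/(2\gamma(\gamma-s))$. For small $\eps$, the error term changes the inverse by $O(\eps s/\gamma^2)$. So Proposition \ref{P.two} applies with
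$$
p+q\le1-\frac1\gamma+\frac{C\eps s}{\gamma^2},\qquad q\le\frac{Cs}{\gamma^2},\qquad\omega\le\frac C\gamma.
$$
We have $\sum_i\beta_i(\beta_i+\beta_{i+1})\le(\sum_i\beta_i)^2=(p+q)^{2h-2}$. The probabilities of hitting $\{x,x+v\}$ sum over $x$ to at most $2(n+1)/\gamma$. Thus the sum of \eqref{kill} over $x$ is at most
$$
\frac{Cnl}{\gamma^4}\Big(1-\frac1\gamma\Big)^{2h-2}e^{(a'+C\eps)l}\le\frac{Cm_n^2}n\,l\,e^{(a'+C\eps)l}.
$$
There are at most $Cr^d=Cne^{-l}$ choices of $v$, and $a'<1$. For small $\eps$ it follows that
\begin{equation}\label{pairs}
\sum_x\sum_{r/2<|v|\le r}\pr(L(x)=L(x+v)=h,\ x\text{ is $j$-good})\le Cm_n^2e^{-cl}.
\end{equation}

Fix such an $\eps$ and let $j_1\ge j_0$. In $D_n(2^{-j_1})$, bound the integrand by $1$ at the sites which are $j$-bad for some $j\ge j_1$. At the other sites, split the ball into the annuli $r/2<|v|\le r$ and a central part with at most $Cn^\delta$ sites. By \eqref{bad} and \eqref{pairs},
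$$
D_n(2^{-j_1})\le C\sum_{j\ge j_1}e^{-cj}+\frac{Cn^\delta}{m_n}.
$$
Since $\delta<1-a$, this proves \eqref{D}. Propositions \ref{P.main} and \ref{P.times} now give the convergence of $\Xi_{n,nt}/m_n$, with $M^a_t:=M_t$.

We turn to $\Xi^+$. Let $\mu_n^{(i)}$ be the measure $\mu_n$ formed with the level $h_n+i$. Then
\begin{equation}\label{plus}
\frac{\Xi^+_{n,\tau}}{\gamma m_n}=\sum_{i\ge0}\frac1\gamma\Big(1-\frac1\gamma\Big)^i\mu_n^{(i)}.
\end{equation}
Proposition \ref{P.main} holds for every sequence of levels with the same $a$. Hence $\e\|\mu_n^{(i)}-M\|\to0$ uniformly in $i\le\gamma^{3/2}$. The other weights in \eqref{plus} have a vanishing sum, so the left side also tends to $M$ for $\e\|\cdot\|$. The proof of Proposition \ref{P.times} applies to $\Xi^+$ without change. This gives \eqref{T1.1}. The convergence holds in probability under the coupling, so it is joint in finitely many times and levels.

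It remains to study the total mass. Apply \eqref{T1.1} at time $1$, with $\lfloor nt\rfloor$ in place of $n$ and with the same level $h_n$. Since $\gamma_{\lfloor nt\rfloor}-\gamma_n\to\kappa\log t$, the normalisation is multiplied by $t^{1+a}+o(1)$. Therefore
$$
|M^a_t|\overset{d}{=}t^{1+a}|M^a_1|.
$$
Together with $\int_0^\infty e^{-t}\e|M^a_t|\,dt=\e|M|=1$, this gives the formula for the mean. In particular, $p_0:=\pr(|M_t^a|=0)$ does not depend on $t$ and is less than one. Splitting the path at time $n$, we see that $|\Xi^+_{n,2n}|$ is at least the maximum of two independent copies of $|\Xi^+_{n,n}|$. Hence $p_0\le p_0^2$, and so $p_0=0$. Theorem \ref{T1} is proved.

For $a>1$, \eqref{one} gives $\pr(\Xi^+_{n,n}\ne0)\le\gamma_nm_n/\pr(\tau\ge n)\to0$, as stated in the introduction.

\section{Proof of Theorem \ref{T2}}
Again we verify \eqref{D}. Now $\gamma_n\sim g(0)b_n$ and
$$
m_n\sim\chi(u)\frac{c_n}{b_n}=\chi(u)\frac{c_n^2}n\to\infty,
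$$
because the variance is infinite. For $v\ne0$, the killed walk observed on $\{x,x+v\}$ has diagonal transition probabilities $1-q_n(v)$, where
$$
\frac1{q_n(v)}=\gamma_n-\frac{G_n(v)G_n(-v)}{\gamma_n}.
$$
This is the expected number of visits to $0$ before the walk hits $v$ or is killed. So it is at least one, and it increases with $n$.

Let $0<|v|\le c_n$, and let $k=k(v)\le n$ be the smallest index with $c_k\ge|v|$. By \eqref{green1}, as $|v|\to\infty$,
$$
\frac1{q_k(v)b_k}\to g(0)-\frac{g(1)g(-1)}{g(0)}.
$$
The limit is positive, since $g(\pm1)/g(0)$ is the probability that $Y$ hits $\pm1$ before $\zeta$. Hence $q_n(v)\le q_k(v)\le C/b_k$. Let $\xi>\alpha-1$. The sequence $b_k/c_k^\xi$ is regularly varying with a negative index, so $b_k/c_k^\xi\ge cb_n/c_n^\xi$ for $k\le n$. It follows that
\begin{equation}\label{qbound}
b_nq_n(v)\le C\big(c_n/|v|\big)^\xi,\qquad0<|v|\le c_n.
\end{equation}
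Since $b_k\to\infty$, there is also a constant $v_0$ such that $q_n(v)\le1/2$ for $v_0<|v|\le c_n$.

For such $v$ apply Proposition \ref{P.two} with $q=q_n(v)$, $p=1-q$ and $\omega=1/\gamma_n$. The $\beta_r$ are binomial probabilities, so $\max_r\beta_r\le C(1+hq)^{-1/2}$. Summing the hitting probabilities over $x$ as before, we get
$$
\sum_x\pr(L(x)=L(x+v)=h)\le\frac{Cn}{\gamma_n^2}\,\frac q{\sqrt{1+hq}}
\le\frac{Cm_n^2}{c_n}\,\frac{b_nq}{\sqrt{1+hq}}.
$$
We claim that the last fraction is at most $C(c_n/|v|)^{\xi'}$ for some $\xi'<1$. If $\alpha<2$, this is \eqref{qbound} with $\xi'=\xi\in(\alpha-1,1)$. If $\alpha=2$, then $h\ge cb_n$, so the fraction is at most $C\sqrt{b_nq}$. We then use \eqref{qbound} with $\xi=3/2$, which gives $\xi'=3/4$. Therefore, for $\eta\le1$,
$$
D_n(\eta)\le\frac{2v_0+1}{m_n}+\frac C{c_n}\sum_{0<|v|\le\eta c_n}\Big(\frac{c_n}{|v|}\Big)^{\xi'}
\le o(1)+C\eta^{1-\xi'}.
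$$
This proves \eqref{D}. Propositions \ref{P.main} and \ref{P.times} give \eqref{T2.1} and \eqref{T2.2}, with $\Lambda^u_t:=\chi(u)M_t$.

To prove \eqref{T2.3}, write $M^{(\lambda)}_u$ for the measure $M^{(\lambda)}$ at level $u$. It is jointly measurable in $u$ and the sample, so we may choose a jointly measurable version of its limit. We saw in the proof of Proposition \ref{P.cond} that $\chi(u)\rho_\lambda(x)$ is the conditional density of $\ell_\zeta(x)$. Hence
$$
\int_0^\infty\varphi(u)\chi(u)M_u^{(\lambda)}(f)\,du
=\e\Big[\int f(x)\varphi(\ell_\zeta(x))\,dx\ \Big|\ K,z_1,\ldots,z_K\Big].
$$
Let $\lambda\to\infty$. By Proposition \ref{P.main} and dominated convergence, the left side tends in $L^1$ to $\int\varphi(u)\Lambda^u_\zeta(f)\,du$. Furthermore, $K/\lambda\to\zeta$ and $z_{\lfloor\lambda t\rfloor\wedge K}\to Y_{t\wedge\zeta}$ in probability, for every $t$. So every integrable function of $\zeta$ and the stopped path can be approximated in $L^1$ by functions of the sample. The right side therefore tends to $\int f(x)\varphi(\ell_\zeta(x))\,dx$. This is \eqref{T2.3} at time $\zeta$, and hence for almost every $t$. Theorem \ref{T2} is proved.

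For Corollary \ref{C.killed}, note that the exit time $T$ of $Y$ from $D$ and the exit point $Y_T$ are almost surely continuous functionals of the path, and that $Y_T\notin D$. So Proposition \ref{P.times} applies.

For Corollary \ref{C.rare}, apply Theorem \ref{T2} with $h_n=1,\ldots,k$. All these levels have $u=0$, so they have the same limit in probability. Regular variation of $c_n$ gives $|\Lambda^0_t|\overset{d}{=}t^{2/\alpha-1}|\Lambda_1^0|$. The value of $\e Z$ then follows from \eqref{T2.2}.

\end{document}
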